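\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[An obstruction to resolving multiplicities]{An obstruction to resolving the multiplicities in branching of symplectic groups and other symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
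\subjclass[2020]{17B10, 22E46, 53D50, 11J81}
\keywords{symplectic group, branching, missing label problem, Gelfand--Zetlin basis, periods}

\begin{abstract}
The Gelfand--Zetlin bases are joint eigenbases of self-adjoint elements of the enveloping algebra with rational eigenvalues. We prove that the multiplicities in branching from $Sp_{2n}$ to $Sp_{2n-2}\times SL_2$, $n\geq3$, cannot be resolved by such operators, of any order. There is a ray of highest weights along which the multiplicities tend to infinity, and on which every invariant self-adjoint operator with rational eigenvalues is a scalar. The same holds for tensor products of representations of $SL_3$ and of all simple groups of rank at least three. In fact it holds for every irreducible symmetric pair that is not multiplicity free, apart from one series and five small pairs which we leave open. The proof shows that such an operator would make a period of a holomorphic differential an algebraic multiple of $\pi$.
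\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask whether branching multiplicities can be resolved in the way that Gelfand and Zetlin resolved them for the general linear and orthogonal groups \cite{GZ}. Their bases are orthogonal. Each basis vector is singled out by the eigenvalues of commuting self-adjoint elements of the enveloping algebra, and these eigenvalues are rational numbers.

For the symplectic groups the first step of the construction already has multiplicities. They have been resolved by Molev, using the twisted Yangian \cite{M}, and by Yacobi, who showed that each multiplicity space for $(Sp_{2n},Sp_{2n-2})$ is canonically an irreducible module for a product $L$ of $n$ copies of $SL_2$ \cite{Y,KY}. The diagonal of $L$ acts as the $SL_2$ that centralizes $Sp_{2n-2}$. As an $SL_2$-module the multiplicity space is therefore a tensor product of $n$ spins, and the usual coupling of spins resolves what is left by integer labels. Neither construction, however, proceeds by diagonalizing self-adjoint elements of the enveloping algebra. It is natural to ask whether these labels, or any other rational labels, are the eigenvalues of such elements.

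The question makes sense for any pair $H\subset G$, and is a form of the \emph{missing label problem}. Invariant operators that supply the missing labels have been written down in many cases \cite{JMPW,Bi,CPV}, and for symmetric pairs there are large commutative algebras of classical invariants \cite{PY}. The eigenvalues found in this way are in general irrational. For $SU(3)\supset SO(3)$, the expectation that this is unavoidable goes back to Racah; see \cite{R,JMPW}. The difficulty is that one has to exclude operators of arbitrarily high order, and we know of no earlier proof that does so.

Our main theorem shows that rational labels do not exist for $(Sp_{2n},Sp_{2n-2}\times SL_2)$ when $n\geq 3$. It also shows that they do not exist for the other irreducible symmetric pairs with multiplicities, with a short list of possible exceptions. This includes the outer multiplicity problem for tensor products, and all symmetric pairs in types $E_6,E_7,E_8$ and $F_4$. Consequently, if we set $G_2$ aside, the special linear and orthogonal groups are the only simple groups with a symmetric subgroup for which a resolution of Gelfand--Zetlin type exists.

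The obstruction is arithmetic. We pass to a ray of weights along which the multiplicity spaces quantize a sphere. This sphere lies in an affine surface that deforms a Kleinian singularity of type $E_6$ or $E_7$. If an operator has rational eigenvalues, then the Bohr--Sommerfeld conditions force them to be asymptotically polynomial in the quantum number. Some periods of the classical motion are then algebraic multiples of $\pi$. But on a surface of type $E$ every such period is a period of a holomorphic differential on a projective curve, and W\"ustholz's theorem gives a contradiction.

The ingredients are known. We use the semiclassical theorems of Charles \cite{Ch} and Ma--Zhang \cite{MZ}, the analytic subgroup theorem \cite{W}, and the classical finite difference argument for integer-valued functions. The appearance of Kleinian singularities in reductions of this kind is known from \cite{ELOR}, and for $\f{sl}_3$ from \cite{CPV}.

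Two limitations should be stated at once. First, the pairs we leave open include Racah's own example $SU(3)\supset SO(3)$. Second, in the symplectic case our operators commute with the $SL_2$ as well as with $Sp_{2n-2}$. We do not decide whether rational labels exist when this symmetry is broken.

\section{Preliminaries}

\subsection{Multiplicity spaces and labels}
Let $\f g$ be a complex semisimple Lie algebra with an involution $\theta$, and put $\f h=\f g^\theta$. The symmetric pair $(\f g,\f h)$ is \textbf{irreducible} if $\f g$ is simple, or if $\theta$ exchanges two simple factors whose sum is $\f g$. Let $H\subset G$ be the corresponding connected groups, with $G$ simply connected. Fix a $\theta$-stable compact form $G_c$ and put $H_c=H\cap G_c$.

Let $V^\lambda$ and $W^\mu$ denote the irreducible representations of $G$ and $H$. The multiplicity space
\[
M^{\lambda/\mu}=\Hom_H(W^\mu,V^\lambda)
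\]
is identified with the space of $H$-highest weight vectors of weight $\mu$ in $V^\lambda$. It inherits the $G_c$-invariant Hermitian form of $V^\lambda$, and the algebra $U(\f g)^H$ acts on it.

\begin{definition}
A \textbf{label} is an element of $U(\f g)^H$ that acts self-adjointly on every $V^\lambda$. A \textbf{rational resolution} of $(\f g,\f h)$ is a commuting family of labels whose eigenvalues are all rational, and whose joint eigenspaces in every $M^{\lambda/\mu}$ are one dimensional.
\end{definition}

We identify $\f g$ with $\f g^*$ by a trace form, so that $S(\f g)$ consists of the polynomial functions of $\xi\in\f g$. The restriction of $\xi$ to $\f h$ is written $\xi_{\f h}$. The orbit of $\lambda$ under $G_c$ and the orbit of $\mu$ under $H_c$ are denoted $O_\lambda$ and $O_\mu$. They consist of Hermitian elements. Let $\cC\subset S(\f g)^H$ be the subalgebra generated by $S(\f g)^G$ and $S(\f h)^H$, and let $\f c$ be the ideal generated by its homogeneous elements of positive degree.

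Four pairs will play a special role. We call them the \textbf{basic pairs}:
\begin{align*}
&\text{(I)}\ \ (\f{sp}_6,\ \f{sp}_4\oplus\f{sp}_2), &&\text{(II)}\ \ (\f{sl}_4,\ \f s(\f{gl}_2\oplus\f{gl}_2)),\\
&\text{(III)}\ \ (\f{so}_5,\ \f{so}_3\oplus\f{so}_2), &&\text{(IV)}\ \ (\f{sl}_3\oplus\f{sl}_3,\ \f{sl}_3).
\end{align*}
Each of them satisfies
\begin{equation}\label{dims}
\dim\f g-\dim\f h=\operatorname{rank}\f g+\operatorname{rank}\f h+2 .
\end{equation}

\subsection{Toeplitz operators}
Let $P$ be a compact K\"ahler manifold with form $\omega_P$, and $\cL$ a Hermitian holomorphic line bundle of curvature $-i\omega_P$. Let $\Pi_N$ be the orthogonal projection onto $H^0(P,\cL^N)$. A \textbf{Toeplitz operator} is a sequence of operators on these spaces with an asymptotic expansion in operator norm
\[
T_N\sim\sum_{k\geq0}N^{-k}\,\Pi_Nf_k\Pi_N,\qquad f_k\in C^\infty(P).
\]
The function $f_0$ is its \textbf{principal symbol}. Toeplitz operators form an algebra on which the principal symbol is multiplicative. If $T_N$ is self-adjoint and $f_0>0$, then $T_N^{-1/2}$ is again Toeplitz \cite{BG}. For $P=O_\lambda$ and $Z\in U(\f g)$ of order $d$, the action of $N^{-d}Z$ on $V^{N\lambda}=H^0(O_\lambda,\cL^N)$ is Toeplitz. Its principal symbol is the leading term of $Z$, restricted to $O_\lambda$.

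We quote two theorems. The first combines \cite{GS} and \cite[\S4.5]{MZ}.

\begin{theorem}\label{reduction}
Let a compact connected group $K$ act on $(P,\cL)$, freely on the zero set of the moment map, and let $(\Sigma,\cL_\Sigma)$ be the quotient. Restriction gives isomorphisms
\[
r_N:H^0(P,\cL^N)^K\longrightarrow H^0(\Sigma,\cL_\Sigma^N).
\]
There is a positive function $w$ on $\Sigma$ such that, for each smooth invariant function $f$, the operator $N^{-\dim K/2}\,r_Nfr_N^*$ is Toeplitz with principal symbol $wf$.
\end{theorem}

Suppose $T_N$ is a Toeplitz operator on $P$ that commutes with $K$ and has principal symbol $f$. Conjugate it by the unitary map $(r_Nr_N^*)^{-1/2}r_N$. The theorem then shows that the restriction of $T_N$ to the $K$-invariants is unitarily equivalent to a Toeplitz operator on $\Sigma$ with principal symbol $f$.

The second theorem gives the Bohr--Sommerfeld conditions to all orders \cite{Ch}.

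\begin{theorem}\label{BS}
Let $\Sigma\cong\mathbb P^1$, and let $T_N$ be a self-adjoint Toeplitz operator on $\Sigma$ with principal symbol $f$. Let $J$ be a small interval of regular values of $f$. Let $\gamma_E\subset f^{-1}(E)$, $E\in J$, be a continuous family of closed Hamiltonian orbits of $f$, with periods $\tau(E)$. Then there are smooth real functions $g_0,g_1,\dots$ on $J$, with $|g_0'|=\tau/2\pi$, such that for each $D$ every solution $E\in J$ of
\[
Ng_0(E)+g_1(E)+\dots+N^{1-D}g_D(E)\in\Z
\]
is within $O(N^{-D-1})$ of an eigenvalue of $T_N$.
\end{theorem}

The theorem is usually stated for connected level sets, and we may reduce to that case. Since $\gamma_E$ separates $\Sigma$, we can change $f$ away from these circles so that they become entire level sets. The relevant eigenvectors of the modified operator are concentrated on the circles. They are therefore approximate eigenvectors of $T_N$ to all orders.

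\section{Main results}

\subsection{Rational labels are scalars}
We exclude two lists of irreducible symmetric pairs, taken up to isomorphism. The first consists of the multiplicity free pairs,
\begin{equation}\label{free}
(\f{sl}_{n+1},\f{gl}_n),\qquad(\f{so}_{n+1},\f{so}_n),
\end{equation}
which have a rational resolution for trivial reasons. The second consists of the pairs that we leave open:
\begin{equation}\label{open}
\begin{gathered}
(\f{so}_{2k+4},\,\f{so}_3\oplus\f{so}_{2k+1})\ \ (k\geq1),\qquad(\f{sl}_3,\f{so}_3),\qquad(\f{sl}_5,\f{so}_5),\\
(\f g_2,\,\f{sl}_2\oplus\f{sl}_2),\qquad(\f{so}_5\oplus\f{so}_5,\,\f{so}_5),\qquad(\f g_2\oplus\f g_2,\,\f g_2).
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Let $(\f g,\f h)$ be an irreducible symmetric pair that is not in \eqref{free} or \eqref{open}. Then there are dominant weights $\lambda,\mu$ with the following properties.
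\begin{enumerate}
\item $\dim M^{N\lambda/N\mu}\to\infty$ as $N\to\infty$.
\item If a label has rational eigenvalues on $M^{N\lambda/N\mu}$ for all large $N$, then it acts on $M^{N\lambda/N\mu}$ by a scalar for all large $N$.
\end{enumerate}
In particular, $(\f g,\f h)$ has no rational resolution.
\end{theorem}

The weights do not depend on the label, and there is no bound on its order. The theorem also excludes eigenvalues such as square roots of integers. Indeed, suppose $Z$ is a label and $p(Z)$ has rational eigenvalues, where $p$ is a nonconstant real polynomial. Then $Z$ has at most $\deg p$ distinct eigenvalues on $M^{N\lambda/N\mu}$ for large $N$.

Since $(\f{sp}_4,\f{sp}_2\oplus\f{sp}_2)\cong(\f{so}_5,\f{so}_4)$, we obtain the following.

\begin{corollary}
Let $n\geq2$. The pair $(Sp_{2n},Sp_{2n-2}\times SL_2)$ has a rational resolution if, and only if, $n=2$.
\end{corollary}

For example, let $n=3$. In Yacobi's group $L=SL_2\times SL_2\times SL_2$, consider the Casimir operator of the diagonal in the first two factors. It has simple rational spectrum on every multiplicity space of $(Sp_6,Sp_4\times SL_2)$. By the corollary, no label has this spectrum.

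\begin{corollary}
Let $G$ be a simple group.
\begin{enumerate}
\item If $G$ is not of type $G_2$, then it has a symmetric subgroup admitting a rational resolution if, and only if, it is locally isomorphic to some $SL_n$ or $SO_n$.
\item If $G$ is $SL_3$ or has rank at least three, then the multiplicities in tensor products of two irreducible representations of $G$ have no rational resolution.
\end{enumerate}
\end{corollary}

\subsection{Overview of the proof}
We reduce the theorem to the basic pairs, and there it rests on three propositions. The first describes the invariants. Give the variables $x,y,z$ weights $a,b,c$, and let $F_0(x,y)$ be a polynomial. We say that these data are \textbf{of type $E$} if
\begin{equation}\label{typeE}
(a,b,c;F_0)=(3,4,6;\ \alpha x^4+\beta y^3)\quad\text{or}\quad(4,6,9;\ \alpha x^3y+\beta y^3),\qquad\alpha\beta\neq0 .
\end{equation}
In both cases $c=a+b-1$.

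\begin{proposition}\label{surface}
Let $(\f g,\f h)$ be a basic pair, and let $K$ be the quotient of $H_c$ by its intersection with the center of $G$.
\begin{enumerate}
\item There are homogeneous $x,y,z\in S(\f g)^H$, defined over $\Qb$, such that the monomials $x^iy^jz^k$ with $k\leq1$ span $S(\f g)^H$ over $\cC$. They satisfy $z^2\equiv F_0(x,y)$ modulo $\f c$, and their degrees together with $F_0$ are of type $E$.
\item There are regular dominant weights $\lambda,\mu$ such that $\{\xi\in O_\lambda:\xi_{\f h}\in O_\mu\}$ is nonempty and $K$ acts freely on it.
\end{enumerate}
\end{proposition}

By a \textbf{surface of type $E$} we mean a surface $X=\{F=0\}\subset\C^3$, where $F\in\Qb[x,y,z]$ is the sum of $z^2-F_0(x,y)$ and terms of lower weight. It carries the form
\[
\omega=\frac{dx\wedge dy}{\partial F/\partial z},
\]
which is regular and nowhere zero on the smooth locus. Given a function $f$ on $X$, let $\eta$ be the $1$-form on the smooth fibers of $f$ that is defined by $df\wedge\eta=\omega$.

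\begin{proposition}\label{periods}
Let $X$ be a surface of type $E$, and let $f$ be a nonconstant regular function on $X$ defined over $\Qb$. For all but finitely many $E\in\Qb$, no nonzero period of $\eta$ on the curve $f^{-1}(E)$ lies in $\pi\Qb$.
\end{proposition}

An integer spectrum has the opposite effect.

\begin{proposition}\label{spectrum}
Let $T_N$ be a self-adjoint Toeplitz operator on $\Sigma\cong\mathbb P^1$ with nonconstant principal symbol $f$. Let $D\geq1$, and let $q$ be a polynomial with real algebraic coefficients. Suppose that $q(N)+N^DT_N$ has integer eigenvalues for all large $N$. Then for infinitely many algebraic numbers $E$, the level set $f^{-1}(E)$ contains a closed Hamiltonian orbit of $f$ whose period is a nonzero element of $\pi\Qb$.
\end{proposition}

We prove these in the next three sections, and combine them in Section~\ref{final}.

\section{Proof of Proposition \ref{surface}}

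\subsection{The invariants}
By the graded Nakayama lemma, it suffices for part (1) to show that $S(\f g)^H/\f c$ is generated by elements $x,y,z$ with $z^2=F_0(x,y)$. Since $H$ is reductive, we may compute in $S(\f g)/\f cS(\f g)$. In this ring $\xi$ and $\xi_{\f h}$ have the characteristic polynomials of nilpotent matrices.

We treat (I), (II) and (III) together. Write the defining representation as $V_1\oplus V_2$, where $\dim V_1=d$ and $\dim V_2=2$. Put
\[
\xi=\begin{bmatrix}A&P\\Q&B\end{bmatrix},\qquad QA^jP=m_j+u_j\in\operatorname{End}(V_2),
\]
where $m_j$ is a scalar and $u_j$ is traceless. Both have degree $j+2$, and they vanish for $j\geq d$ because $A^d=0$.

Apply the first fundamental theorem for $Sp(V_1)$, $GL(V_1)$ or $O(V_1)$ \cite{P}. In case (III) the use of $O(V_1)$ is legitimate because $-1\in O(V_1)$ acts on $\f g$ as $-1\in SO(V_2)$ does. We find that $S(\f g)^H/\f c$ is generated by the $m_j$ and by the invariants of $B$ and the $u_j$ under $SL(V_2)$, or under $SO(V_2)$ in case (III).

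For traceless $u,v$ put $(u,v)=\frac12\tr(uv)$, so that $\det(s-u)=s^2-(u,u)$. The matrix $B$ is traceless and $(B,B)=0$. We have
\[
t^{d+2}=\det(t-\xi)=t^d\det\bigl(t-B-Q(t-A)^{-1}P\bigr).
\]
With $U=B+\sum_ju_jt^{-j-1}$, this reads
\begin{equation}\label{master}
\Bigl(t-\sum_jm_jt^{-j-1}\Bigr)^2-(U,U)=t^2 .
\end{equation}
The constant term gives $m_0=0$. We compare the remaining coefficients case by case.

\emph{Case} (I). The operator $QA^jP$ is self-adjoint for the symplectic form when $j$ is even, and skew-adjoint when $j$ is odd. Hence $u_0=u_2=0$ and $m_1=m_3=0$. The $SL_2$-invariants of $B,u_1,u_3$ are generated by their scalar products and their triple product $z$. With $x=(B,u_1)$ and $y=(B,u_3)$, equation \eqref{master} gives
\[
m_2=-x,\qquad(u_1,u_1)=-2y,\qquad(u_1,u_3)=\tfrac12x^2,\qquad(u_3,u_3)=0 .
\]
So $x,y,z$ generate, and they have degrees $4,6,9$. After scaling $z$, its square is the Gram determinant of $B,u_1,u_3$. This determinant equals $x^3y+2y^3$.

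\emph{Case} (II). Put $x=(B,u_0)$ and $y=(B,u_1)$, and let $z$ be the triple product of $B,u_0,u_1$. Equation \eqref{master} gives
\[
m_1=-x,\qquad(u_0,u_0)=-2y,\qquad(u_0,u_1)=0,\qquad(u_1,u_1)=x^2 .
\]
The degrees are $3,4,6$, and the Gram determinant is $z^2=2y^3-x^4$.

\emph{Case} (III). Here $B=0$ and $m_1=0$. The element $u_1$ lies on the line $\f{so}_2$, while $u_0$ and $u_2$ lie in the plane orthogonal to it. Let $x$ be the coordinate of $u_1$, scaled so that $(u_1,u_1)=x^2$. Put $y=m_2$, and let $z$ be the determinant of $u_0,u_2$ in their plane. Equation \eqref{master} gives
\[
(u_0,u_0)=-2y,\qquad(u_0,u_2)=-\tfrac12x^2,\qquad(u_2,u_2)=y^2 .
\]
Again $x,y,z$ generate and have degrees $3,4,6$. Now $z^2=-2y^3-\frac14x^4$.

\emph{Case} (IV). Write $\xi=(A,B)$, so that $\xi_{\f h}$ corresponds to $A+B$. Put
\[
x=\tr A^2B,\qquad y=\tr A^2B^2,\qquad z=\tr A^2B^2AB-\tr B^2A^2BA .
\]
By \cite{T}, $S(\f g)^H$ is a free module over the polynomial ring $\cC[x,y]$ with basis $1$ and $\tr A^2B^2AB$. Transposing $A$ and $B$ fixes $\cC[x,y]$ and changes the sign of $z$. Since $z\neq0$, as we see below, $1,z$ is also a basis and $z^2\in\cC[x,y]$. For reasons of degree, $z^2\equiv\alpha x^4+\beta y^3$ modulo $\f c$.

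Take $A=e_{12}+e_{23}$. For $B=e_{21}-e_{32}$ we find $x=0$ and $z=-2$. For $B=e_{31}-e_{12}$ we find $y=0$ and $z=-1$. In both cases $A$, $B$ and $A+B$ are nilpotent. Hence $\alpha\beta\neq0$, and part (1) is proved.

\subsection{The choice of weights}
Put $r=\operatorname{rank}\f g+\operatorname{rank}\f h$. By \eqref{dims} we have $\dim S(\f g)^H\geq r+2$. This ring is finite over $\cC[x,y]$, so the $r$ generators of $\cC$ are algebraically independent.

Consider the map that sends a Hermitian $\xi$ to the pair $(\lambda,\mu)$ with $\xi\in O_\lambda$ and $\xi_{\f h}\in O_\mu$. By the independence, the image of any nonempty open set has nonempty interior. We may therefore choose a rational point $(\lambda,\mu)$ in the image that avoids any given finite set of hyperplanes, and then scale it to be integral. In particular we take $\lambda$ and $\mu$ regular.

Suppose $g\in H_c$ fixes $\xi$ and is not central in $G$. Then $g$ fixes $\xi_{\f h}$ as well. Let $Y$ be an eigenspace of $g$ in the defining representation. In cases (I)--(III) we have $Y=(Y\cap V_1)\oplus(Y\cap V_2)$, so that
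\[
\tr\xi|_Y=\tr\xi_{\f h}|_Y .
\]
In case (IV) we have instead $\tr(A+B)|_Y=\tr A|_Y+\tr B|_Y$. In cases (II) and (IV) this is one of finitely many nontrivial linear relations between $\lambda$ and $\mu$. The same is true in cases (I) and (III) if the eigenvalue is not $\pm1$, since $Y$ is then isotropic. We avoid all these hyperplanes.

It remains to consider $g^2=1$ in cases (I) and (III). Then $g$ acts on $V_2$ by a sign, and the eigenspace $Y$ for the opposite sign is a nonzero subspace of $V_1$. On $Y$ we have $\xi=\xi_{\f h}$. If $\dim Y\geq2$, then $\xi$ and $\xi_{\f h}$ share a nonzero eigenvalue. This again confines $(\lambda,\mu)$ to finitely many hyperplanes.

If $\dim Y=1$, we are in case (III). Then $\xi$ lies in $\f{so}_4=\f{sl}_2\oplus\f{sl}_2$, and $\xi_{\f h}$ is its projection to a Cartan subalgebra. Therefore
\[
\min(|\mu_1+\mu_2|,|\mu_1-\mu_2|)\leq\lambda_1-\lambda_2 .
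\]
This inequality fails for $\xi=i(e_1\wedge e_2+e_3\wedge e_4)$, where $V_1=\langle e_1,e_2,e_3\rangle$, since there $\lambda=(1,1)$ and $\mu=(1,0)$. We choose $(\lambda,\mu)$ in the image of a neighborhood of this element on which the inequality fails. This completes the proof of Proposition~\ref{surface}.

\section{Proof of Proposition \ref{periods}}

The ring $\cO(X)$ is filtered by weight. Its associated graded ring is the coordinate ring of the cone $X_0=\{z^2=F_0\}$. By Klein's classical description, $X_0=\C^2/\Gamma$, where $\Gamma$ is the binary tetrahedral or binary octahedral group. An element of weight $d$ corresponds to a $\Gamma$-invariant binary form of degree $2d$. The main property of these groups that we use is that \emph{every orbit of $\Gamma$ on $\mathbb P^1$ has at least four points}.

\begin{lemma}\label{firstkind}
The surface $X$ has finitely many singular points. For nonconstant $f\in\cO(X)$ and all but finitely many $E$, the curve $f^{-1}(E)$ is smooth, and $\eta$ extends holomorphically to its smooth compactification.
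\end{lemma}

\begin{proof}
Homogenize $F$ with a variable $t$ of weight one, and let $\mathcal Y\subset\C^4$ be the resulting hypersurface. Its part $t\neq0$ is $X\times\C^\times$, and its part $t=0$ is $X_0$.

Let $p\in X_0\setminus\{0\}$. Then $X_0$ and $\mathcal Y$ are smooth at $p$. Let $S\subset\mathcal Y$ be a small smooth surface through $p$ that is transverse to the $\C^\times$-orbit of $p$. It has local coordinates $(t,w)$, and $S\setminus\{t=0\}\to X$ is a local isomorphism. Finitely many such slices cover a neighborhood of infinity in $X$. Hence the singular locus of $X$ is compact, and so finite. A general fiber of $f$ is then smooth and avoids it.

The residue $3$-form of $\mathcal Y$ is nowhere zero near $p$. It equals $t\,\omega\wedge dt$, because $a+b-c=1$. Contracting with the Euler vector field, we find that on $S$
\begin{equation}\label{pole}
\omega=(\text{unit})\cdot t^{-2}\,dt\wedge dw .
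\end{equation}

Let $d>0$ be the weight of $f$. On $S$ we have $f=t^{-d}\tilde f$, where $\tilde f(0,w)$ is the restriction of the leading term of $f$. Let $m$ be the order of vanishing of $\tilde f(0,w)$ at $p$. The map $\C^2\setminus\{0\}\to X_0\setminus\{0\}$ is unramified. So $m$ is the multiplicity of a root of a nonzero invariant binary form of degree $2d$, or is zero. Each root has at least four translates, and therefore
\begin{equation}\label{mult}
2m\leq d .
\end{equation}

Blow up points of $S$ until $f$ becomes a map to $\mathbb P^1$. A general fiber of $f$ meets the locus $t=0$ only at general points of divisors on which $f$ is nonconstant, and $df\neq0$ at these points. It therefore suffices to show that $\omega$ has no pole along such a divisor.

Let $v$ be the valuation of this divisor. Then $v(\tilde f)=d\,v(t)>0$. So the center of $v$ is a point at which $\tilde f$ vanishes. We may take this point to be $p$, and then $m\geq1$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the divisor $\{t=0\}+\frac1m\{\tilde f=0\}$ is log canonical near $p$. This means that
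\[
1+\ord_v(dt\wedge dw)\geq v(t)+\tfrac1m\,v(\tilde f).
\]
Combining this with \eqref{pole} and \eqref{mult} gives
\[
\ord_v\omega\geq\Bigl(\frac dm-1\Bigr)v(t)-1\geq v(t)-1\geq0 .
\]

Thus $\eta$ is holomorphic on the branches at infinity of a general fiber, after these are lifted to the slices. A form with a pole still has a pole after a ramified covering. So $\eta$ is holomorphic on the branches themselves.
\end{proof}

The next lemma is a known consequence of the analytic subgroup theorem \cite{W}; see \cite{HW}. We use that theorem in the following form. Let $\mathcal G$ be a connected commutative algebraic group over $\Qb$, and let $\f b\subset\Lie\mathcal G$ be a subspace defined over $\Qb$. Suppose that $u\in\f b\otimes\C$ and that $\exp u$ is an algebraic point. Then there is a connected algebraic subgroup $\mathcal H$ with $u\in\Lie\mathcal H\otimes\C$ and $\Lie\mathcal H\subset\f b$.

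\begin{lemma}\label{wustholz}
Let $\eta$ be a holomorphic $1$-form on a smooth projective curve, both defined over $\Qb$. Then no nonzero period of $\eta$ lies in $\pi\Qb$.
\end{lemma}

\begin{proof}
Suppose $\int_\gamma\eta=2\pi i\kappa$ with $\kappa\in\Qb^\times$. Let $A$ be the Jacobian, and put $\mathcal G=A\times\mathbb G_m$ and $u=(\gamma,2\pi i)$. Then $\exp u$ is the identity, and $u$ lies in the kernel $\f b$ of the invariant form $\eta-\kappa\,ds/s$.

Let $\mathcal H$ be the subgroup given by the theorem. It projects onto $\mathbb G_m$, so it is not an abelian variety. Its projection to $A$ therefore has infinite kernel, which means that $\mathcal H$ contains $\mathbb G_m$. Then $\Lie\mathbb G_m\subset\f b$, and this forces $\kappa=0$, a contradiction.
\end{proof}

For algebraic $E$, the components of $f^{-1}(E)$ and the form $\eta$ are defined over $\Qb$. Proposition~\ref{periods} now follows from Lemmas \ref{firstkind} and \ref{wustholz}.

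\section{Proof of Proposition \ref{spectrum}}

By Sard's theorem we can choose $J$ and $\gamma_E$ as in Theorem~\ref{BS}. Solve the Bohr--Sommerfeld equation for $E$ by the implicit function theorem. We obtain an open interval $I$ and smooth functions $e_0,\dots,e_D$ on it, with $e_0=g_0^{-1}$. For all large $N$ and all integers $j$ with $j/N\in I$, the operator $T_N$ has an eigenvalue
\[
\sum_{k=0}^DN^{-k}e_k(j/N)+O(N^{-D-1}).
\]
Put $R_k(j,N)=N^{D-k}e_k(j/N)$, which is homogeneous of degree $D-k$. By hypothesis there are integers
\[
n(j,N)=q(N)+\sum_{k=0}^DR_k(j,N)+O(N^{-1}).
\]

Let $\alpha=(\alpha_1,\alpha_2)$ with $|\alpha|=D$, and let $\Delta^\alpha$ be the corresponding iterated forward difference in $(j,N)$. Then $\Delta^\alpha R_k$ is an average of the derivative $\partial^\alpha R_k$, which is homogeneous of degree $-k$. For fixed $s\in I$ and $j=\lfloor sN\rfloor$ it follows that
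\begin{equation}\label{diff}
\Delta^\alpha n(j,N)=\Delta^\alpha q(N)+\partial^\alpha R_0(s,1)+O(N^{-1}).
\end{equation}
The left hand side is an integer.

Suppose $\alpha_1\geq1$. Then $\Delta^\alpha q=0$, so $\partial^\alpha R_0(s,1)$ is a limit of integers for every $s$. By continuity it is a constant integer.

Now let $\alpha=(0,D)$. Subtracting the relations \eqref{diff} for two values of $s$ shows in the same way that $\partial^\alpha R_0(s,1)$ is a constant $\kappa$. The distance from the polynomial $\Delta^\alpha q(N)+\kappa$ to $\Z$ then tends to zero. A polynomial with this property is integer valued. To see this, note that its highest nonzero difference is a constant integer, subtract the corresponding multiple of a binomial coefficient, and use induction on the degree. Since $q$ has algebraic coefficients, $\kappa$ is algebraic.

Thus all derivatives of $R_0$ of order $D$ are algebraic constants. By Euler's identity
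\[
R_0(j,N)=\sum_{|\alpha|=D}\frac{\partial^\alpha R_0}{\alpha!}\,j^{\alpha_1}N^{\alpha_2},
\]
so $e_0$ is a polynomial with algebraic coefficients. For each rational $s\in I$ the number $E=e_0(s)$ is algebraic, and
\[
\tau(E)=2\pi|g_0'(E)|=\frac{2\pi}{|e_0'(s)|}
\]
is a nonzero element of $\pi\Qb$. As $e_0$ is injective on $I$, there are infinitely many such $E$. This proves the proposition.

\section{Proof of Theorem \ref{main}}\label{final}

\subsection{The basic pairs}
Let $(\f g,\f h)$ be a basic pair, and choose $\lambda,\mu$ by Proposition~\ref{surface}(2). Any positive multiple of $(\lambda,\mu)$ is an equally good choice. So we may assume that both weights are trivial on the central elements of $G$ that lie in $H$.

Put $M_N=M^{N\lambda/N\mu}$. By the Borel--Weil theorem, $M_N$ is the space of $K$-invariant sections of $\cL^N$ on the product of $O_\lambda$ with the dual of $O_\mu$. The reduced space is
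\[
\Sigma=\{\xi\in O_\lambda:\xi_{\f h}\in O_\mu\}/K .
\]
By \eqref{dims} it is a smooth complex curve. It is a GIT quotient of a product of flag varieties, hence unirational, and so $\Sigma\cong\mathbb P^1$. Theorem~\ref{reduction} shows that $\dim M_N\to\infty$.

Proposition~\ref{surface}(1) gives a homogeneous relation that expresses $z^2$ in terms of the monomials $x^iy^jz^k$, $k\leq1$, with coefficients in $\cC$. Replace the elements of $\cC$ by their constant values on $\Sigma$. The result is the equation $F=0$ of a surface $X$ of type $E$, and $(x,y,z)$ defines a map $\phi:\Sigma\to X$. The monomials $x^iy^jz^k$ with $k\leq1$ form a basis of $\cO(X)$.

\begin{lemma}\label{bracket}
The map $\phi^*:\cO(X)\to C^\infty(\Sigma)$ is injective. Under it, the Poisson bracket of $\Sigma$ restricts to $\kappa$ times the bracket defined by $\omega$, for some $\kappa\in\Qb^\times$.
\end{lemma}

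\begin{proof}
The image of $\phi^*$ is the algebra of restrictions of elements of $S(\f g)^H$. It is stable under complex conjugation. It separates the points of $\Sigma$, because invariants separate the orbits of a compact group. Hence its spectrum has dimension at least two. As $\cO(X)$ is a domain of dimension two, $\phi^*$ is injective.

On invariant polynomials, the bracket of $\Sigma$ is the Lie--Poisson bracket up to a power of $i$. It therefore defines a bracket on $\cO(X)$ which is defined over $\Qb$, and for which $\{x,y\}$ has weight at most $a+b-1=c$. On the smooth locus of $X$, this bracket is a function $\kappa$ times the bracket of $\omega$. By Lemma~\ref{firstkind} the hypersurface $X$ is normal, so $\kappa\in\cO(X)$.

We have $\{x,y\}=\pm\kappa\,\partial F/\partial z$, and $\partial F/\partial z$ has weight $c$. Since $\cO(X_0)$ is a domain, $\kappa$ has weight at most zero. It is therefore an algebraic constant. It is nonzero, because $\Sigma$ is symplectic and the functions in question separate its points.
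\end{proof}

For the reduction in the next subsection, we allow the operator to depend polynomially on $N$.

\begin{proposition}\label{basic}
Let $Z(N)$ be a polynomial in $N$ with coefficients in $U(\f g)^H$. Suppose that for all large $N$ the action of $Z(N)$ on $M_N$ is self-adjoint and has rational eigenvalues. Then it is scalar for all large $N$.
\end{proposition}

\begin{proof}
For each monomial $m=x^iy^jz^k$ with $k\leq1$, let $\hat m\in U(\f g)^H$ be its symmetrization. By Proposition~\ref{surface}(1) and induction on the order, the $\hat m$ span $U(\f g)^H$ over the product of the centers of $U(\f g)$ and $U(\f h)$. Elements of these centers act on $M_N$ by polynomials in $N$. We may therefore assume that
\[
Z(N)=\sum_mc_m(N)\,\hat m,\qquad c_m\in\C[N].
\]

We first make the coefficients algebraic. Regard the real and imaginary parts of the finitely many coefficients of the $c_m$ as unknowns. For each large $N$, require that $Z(N)$ be self-adjoint on $M_N$ and have the given characteristic polynomial. These are polynomial equations with real algebraic coefficients, and finitely many of them imply the rest. They have a real solution, and hence a real algebraic solution. Whether a self-adjoint operator is scalar depends only on its characteristic polynomial. So we may assume that $c_m\in\Qb[N]$.

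Multiply $Z(N)$ by a positive integer, so that it becomes a polynomial in $N$ and in a Chevalley basis whose coefficients are algebraic integers. Its eigenvalues on $V^{N\lambda}$ are then algebraic integers. Hence its eigenvalues on $M_N$ are integers.

Suppose that $c_m\neq0$ for some $m\neq1$. Let $D$ be the maximum of $\deg c_m+\deg m$ over all such $m$. Let $q$ be the sum of the terms of $c_1$ of degree greater than $D$. On $M_N$ we have $Z(N)=q(N)+O(N^D)$, so self-adjointness shows that $q$ is real.

By Theorem~\ref{reduction}, the operator $T_N=N^{-D}(Z(N)-q(N))$ on $M_N$ is unitarily equivalent to a self-adjoint Toeplitz operator on $\Sigma$. Its principal symbol is $\phi^*f$, where
\[
f=\sum_m\bigl(\text{coefficient of }N^{D-\deg m}\text{ in }c_m\bigr)\,m .
\]
This function on $X$ is nonconstant and defined over $\Qb$. By Lemma~\ref{bracket}, $\phi^*f$ is nonconstant too.

Proposition~\ref{spectrum} now provides infinitely many algebraic $E$ for which the level $\phi^*f=E$ contains a closed orbit $\gamma$ of period $\tau\in\pi\Qb^\times$. For all but finitely many of them, the curve $f^{-1}(E)$ is smooth and lies in the smooth locus of $X$. By Lemma~\ref{bracket}, $\phi\circ\gamma$ is an integral curve of $\kappa$ times the Hamiltonian vector field of $f$ on $X$. The form $\eta$ takes the value $\pm1$ on that vector field. Hence
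\[
\int_{\phi\circ\gamma}\eta=\pm\kappa\tau\in\pi\Qb^\times .
\]
This contradicts Proposition~\ref{periods}. Therefore $Z(N)=c_1(N)$ is scalar.
\end{proof}

\subsection{Passage to Levi subalgebras}
Let $(\f g,\f h)$ be a symmetric pair, and let $\zeta\in\f h$ be a Hermitian element with integer eigenvalues on $\f g$. Its centralizer is a $\theta$-stable Levi subalgebra $\f l=\f g_0\oplus\f z$, where $\f g_0$ is semisimple and $\f z$ is the center. Put $\f h_0=\f g_0^\theta$. In this situation we say that $(\f g,\f h)$ \textbf{contains} $(\f g_0,\f h_0)$. This relation is transitive.

\begin{lemma}\label{levi}
The conclusions of Theorem~\ref{main} hold for every symmetric pair that contains a basic pair.
\end{lemma}

\begin{proof}
Let $(\lambda_0,\mu_0)$ be the weights chosen above for $(\f g_0,\f h_0)$. Let $\f u$ be the sum of the positive eigenspaces of $\operatorname{ad}\zeta$. Extend the positive systems of $\f g_0$ and $\f h_0$ by the roots of $\f u$ and $\f u\cap\f h$ respectively.

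View $\zeta$ as a character of $\f l$ by means of the Killing form, and put
\[
\lambda=\lambda_0+C\zeta,\qquad\mu=\mu_0+C\zeta .
\]
For a large integer $C$ these weights are dominant. After multiplying $\lambda_0$, $\mu_0$ and $C$ by a common positive integer, they are also integral.

The top eigenspace of $\zeta$ in $V^{N\lambda}$ is killed by $\f u$. It is the irreducible $\f g_0$-module of highest weight $N\lambda_0$, and $\f z$ acts on it by $NC\zeta$. Every vector of $\f h$-weight $N\mu$ lies in this eigenspace. Hence
\[
M^{N\lambda/N\mu}=M^{N\lambda_0/N\mu_0},
\]
compatibly with the Hermitian forms. This gives property (1).

A label $Z$ commutes with $\zeta$. It is therefore congruent modulo $U(\f g)\f u$ to an $\f h_0$-invariant element of $U(\f l)=U(\f g_0)\otimes S(\f z)$. So $Z$ acts on the multiplicity space as a polynomial in $N$ with coefficients in $U(\f g_0)^{\f h_0}$. Property (2) follows from Proposition~\ref{basic}.
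\end{proof}

\subsection{Completion of the proof}
It remains to check that every irreducible symmetric pair outside \eqref{free} and \eqref{open} contains a basic pair. We go through Cartan's list \cite[Chapter VI]{Kn}. Suppose $\theta$ preserves a Cartan subalgebra and a system of simple roots. Then every $\theta$-stable subdiagram gives a contained pair: take for $\zeta$ the sum of the fundamental coweights of the other nodes.

\emph{Pairs in which $\theta$ exchanges two disjoint, non-adjacent subdiagrams of type $A_2$.} These contain (IV). They include
\begin{itemize}
\item $(\f k\oplus\f k,\f k)$ for $\f k$ simple and not of type $A_1$, $B_2$ or $G_2$;
\item $(\f{sl}_n,\f{so}_n)$ for $n\geq6$, and $(\f{sl}_{2n},\f{sp}_{2n})$ for $n\geq3$;
\item both outer involutions of $E_6$.
\end{itemize}

\emph{The remaining classical pairs.} Taking a block of the same form as the given pair, we see that
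\begin{itemize}
\item $(\f{sp}_{2p+2q},\f{sp}_{2p}\oplus\f{sp}_{2q})$ contains (I) if $p+q\geq3$;
\item $(\f{sl}_{p+q},\f s(\f{gl}_p\oplus\f{gl}_q))$ contains (II) if $p,q\geq2$;
\item $(\f{sp}_{2n},\f{gl}_n)$ contains $(\f{sp}_4,\f{gl}_2)\cong$ (III) if $n\geq2$;
\item $(\f{so}_{p+q},\f{so}_p\oplus\f{so}_q)$ contains (III) if $p$ is even and $q\geq3$ is odd;
\item $(\f{so}_{p+q},\f{so}_p\oplus\f{so}_q)$ contains $(\f{so}_6,\f{so}_2\oplus\f{so}_4)\cong$ (II) if $p$ and $q\geq4$ are even.
\end{itemize}
Next consider $(\f{so}_{p+q},\f{so}_p\oplus\f{so}_q)$ with $p,q\geq4$, and $(\f{so}_{2n},\f{gl}_n)$ with $n\geq4$. Here $\theta$ is conjugation by a matrix with two eigenspaces. There is an isotropic subspace of dimension four that meets each eigenspace in a plane. The corresponding subalgebra $\f{sl}_4$ gives (II).

\emph{Inner involutions of $E_6$, $E_7$ and $E_8$.} By the theorem of Borel and de Siebenthal, we may assume that $\theta$ is $-1$ on exactly one simple root space and $+1$ on the others. If that node is trivalent, it is the middle of a subdiagram $A_3$, which gives (II). Otherwise it is the end of the tail of a subdiagram $D_k$ with $k\geq4$. This gives $(\f{so}_{2k},\f{so}_2\oplus\f{so}_{2k-2})$, which was treated above.

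\emph{The two involutions of $F_4$.} Number the simple roots so that $\alpha_1,\alpha_2$ are long and $\alpha_3,\alpha_4$ are short. Consider the involution that is $-1$ only on $\alpha_4$, and the one that is $-1$ only on $\alpha_1$ and $\alpha_4$. The first fixes all long root spaces and the second does not, so they represent the two conjugacy classes. For both, the subdiagram $\{\alpha_2,\alpha_3,\alpha_4\}$ gives (I).

The pairs that have not appeared are those in \eqref{free} and \eqref{open}, up to the usual isomorphisms in low rank. By Lemma~\ref{levi}, this completes the proof of Theorem~\ref{main}.

\end{document}
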